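\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fl}{\overline{\mathbb F}_\ell}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bX}{\mathbf X}
\newcommand{\bl}{\boldsymbol\lambda}
\newcommand{\bO}{\boldsymbol\Omega}
\newcommand{\ee}{\mathsf e}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ind}{\operatorname{Ind}}
\renewcommand{\arraystretch}{1.3}

\title[Degenerate Principal Series and the Forms of $E_6$]{Complex and Modular Degenerate Principal Series of Reductive $p$-adic Groups, and the Forms of $E_6$}
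\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 20G41, 20C20}

\begin{document}

\begin{abstract}
We determine when a representation induced from a character of a parabolic subgroup is irreducible. The group is any connected reductive $p$-adic group, not necessarily quasi-split, and the coefficients are complex or of any characteristic $\ell\neq p$. For split groups we also prove a modular unique subrepresentation theorem. We list the reducibility points for the maximal parabolic subgroups of all forms of $E_6$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-Archimedean local field of residual characteristic $p$. Let $P=MN$ be a parabolic subgroup and let $\Omega$ be a smooth character of $M$. The study of the degenerate principal series $\pi=i_P\Omega$ (normalized induction) begins with two questions:
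\begin{itemize}
\item For which $\Omega$ is $\pi$ irreducible?
\item When it is reducible, how many irreducible subrepresentations does it have?
\end{itemize}

Halawi and Segal \cite[Theorem 4.2]{HS6} answered both, by a computer calculation, when $G$ is split and simply-connected of type $E_6$, $P$ is maximal and the coefficients are complex. In this paper the first question is answered without any of these restrictions. Our main results are Theorems \ref{Thm:A}, \ref{Thm:B} and \ref{Thm:E6}, which may be summarized as follows.

\begin{Cor}
Let $G$, $P$ and $\Omega$ be arbitrary, with coefficients in $\C$ or in $\Fl$ for a prime $\ell\ne p$.
\begin{enumerate}
\item $\pi$ is irreducible if and only if $\Omega$ satisfies the conditions $(\mathbf C)$ and $(\mathbf R)$ of Section \ref{Sec:Prel}. These involve only the Weyl group and the rank one $c$-functions.
\item Over $\Fl$, $\pi$ is irreducible if and only if $i_P\widetilde\Omega$ is irreducible for every lift $\widetilde\Omega$ of $\Omega$ to characteristic zero.
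\item If $G$ is split and $\Omega$ satisfies $(\mathbf R)$ and the half of $(\mathbf C)$ that concerns the roots in $N$, then $\pi$ has a unique irreducible subrepresentation, which occurs with multiplicity one.
\end{enumerate}
\end{Cor}

There is no assumption on $p$, on the ramification of $G$ or $\Omega$, or on the banality of $\ell$. Our answer to the second question is partial. For split $E_6$, part (3) extends the uniqueness of the subrepresentation on the dominant side to all $P$ and all $\ell\neq p$. We do not extend the count of subrepresentations on the anti-dominant side made in \cite{HS6}.

The closest earlier results are the following:
\begin{itemize}
\item \cite{HS6,HS7,HS8} for maximal parabolic subgroups of split groups of type $E_n$, and \cite{KLM} and its references for classical groups, all over $\C$.
\item \cite{Mu,K82} for complex principal series, and \cite{Lu} for supercuspidal inducing data. Our criterion is modelled on these.
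\item \cite{CS,HM,BC} for generic standard modules. By Aubert duality, they treat non-unitary complex degenerate principal series of quasi-split groups.
\item \cite{MS} for inner forms of $GL_n$ and \cite{Ku} for unramified $U(2,1)$ over $\Fl$, and \cite{Dr} for classical groups at banal primes.
\item \cite{Da,DHKM} for generic irreducibility over $\Fl$.
\end{itemize}

Two tools are missing in general. A group that is not quasi-split has no Whittaker theory of the kind used in \cite{CS}, and over $\Fl$ there is no Langlands classification. We replace them by an explicit element of the group algebra of a minimal Levi subgroup, which isolates the leading exponent of $\pi$ and vanishes there to the least possible order. It is built from an equivariant $K$-theory class, in the spirit of \cite{KL}. The unequal parameters of non-split groups are accommodated by the exotic representations of Kato \cite{K09} and their analogues in characteristics $2$ and $3$, used by Antor \cite{An}. We need only the weights of these representations.

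The contents of the paper are as follows:
\begin{itemize}
\item Section \ref{Sec:Prel} fixes notations and formulates $(\mathbf C)$ and $(\mathbf R)$.
\item Section \ref{Sec:Method} proves the general theorems.
\item Section \ref{Sec:E6} applies them to the forms of $E_6$.
\item Appendix \ref{App} contains a lemma on reflection groups.
\end{itemize}

\section{Preliminaries and Notations}\label{Sec:Prel}

Let $F$ be the local field, $q$ the order of its residue field and $\nu$ its absolute value. Fix a minimal parabolic subgroup $B=M_0U\subset P$ with $M_0\subset M$, and let $\bar P=M\bar N$ be opposite to $P$. Let $W$ be the relative Weyl group and $\Phi=\Phi_N\sqcup\Phi_M\sqcup\Phi_{\bar N}$ the set of indivisible relative roots. Let $\Delta_M$ be the set of simple roots of $M$ and $W^M=\{w\in W\mid w\Delta_M>0\}$. For $w\in W^M$ put
\[
I_w=\{\alpha\in\Phi_N\mid w\alpha<0\},\qquad \bar I_w=\{\alpha\in\Phi_{\bar N}\mid w\alpha<0\}.
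\]
Replacing $B$ by $B'=(B\cap M)\bar N$ exchanges $P$ with $\bar P$ and exchanges these two families of sets.

Write $M^1$ for the common kernel of the unramified characters of $M$. The lattice $\Lambda=M/M^1$ is a quotient of $X=M_0/M_0^1$. A character $\omega$ of $M$ is determined by its \emph{leading exponent} $\lambda_\omega=\omega\delta_{B\cap M}^{-1/2}$, a character of $M_0$. Put
\[
E_\omega=\{w\in W^M\mid w\lambda_\omega=\lambda_\omega\},\qquad W_\omega=\{w\in E_\omega\mid w\Delta_M=\Delta_M\}.
\]
Thus $W_\omega$ is the stabilizer of $\omega$ in $N_G(M)/M$. It acts faithfully on $\Lambda$.

\subsection{Coefficients and Walls}
The coefficient field $k$ is $\C$ or $\Fl$. In the first case let $\cO=\C$. In the second, identify $\overline{\mathbb Q}_\ell$ with $\C$ and let $\cO=\overline\Z_\ell$. We use the positive root $q^{1/2}\in\cO$. We write $a\equiv1$ if $a\in\cO$ reduces to $1\in k$.

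Fix $\Omega:M\to k^\times$. A \emph{lift} of $\Omega$ is a smooth character $M\to\cO^\times$ that reduces to $\Omega$. Let $\Omega_0$ be the Teichm\"uller lift, or $\Omega$ itself if $k=\C$. Then $W_{\Omega_0}=W_\Omega$. The complex unramified twists of $\Omega_0$ form a torus $\bX$ with coordinate ring $\C[\Lambda]$.

Let $L$ be a Levi subgroup in which $M$ is a maximal proper Levi subgroup. Let $x\in\Lambda$ be primitive on the line spanned by the coroots of $L$. A \emph{wall} is a hypersurface
\[
Y=\{e^x=\zeta\}\subset\bX,\qquad \zeta\equiv1 .
\]
Every wall contains a lift of $\Omega$. The projection of the real part of $\omega\in Y$ to the span of the roots of $L$ does not depend on $\omega$. According to its sign relative to $P\cap L$, we call $Y$ \emph{dominant}, \emph{unitary} or \emph{anti-dominant}. A \emph{general} point of $Y$ is one outside a suitable countable union of proper subvarieties. For a general point $\omega$, the stabilizer of $\lambda_\omega$ in $W$ fixes the leading exponents of all points of $Y$, so it lies in $W_L$.

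Let $R$ be the localization of $\cO[\Lambda]$ at the kernel of the map $\cO[\Lambda]\to k$, $e^x\mapsto1$. A rational function is \emph{elementary} if it is a unit of $R$ times a product of integral powers of equations $e^x-\zeta$ of walls. An elementary function of order zero along every wall is a unit.

\subsection{Rank One Factors}
We use the standard intertwining operators $J_{P'|P}$, with their rationality, adjunction and product formulas \cite[IV.1--IV.3]{Wa}. Haar measures on unipotent groups are chosen so that compact open subgroups have volumes in $p^\Z$.

Let $\sigma=\Omega_0|_{M_0^1}$. For $\alpha\in\Phi$, the composition of the two rank one operators attached to $\alpha$ is a scalar $j_\alpha$. We view it as a rational function of the complex characters $\mu$ of $M_0$ that extend $\sigma$. Let $h_\alpha\in X$ be primitive on the line of $\alpha^\vee$, with the sign for which $|\alpha(h_\alpha)|<1$. The $h_\alpha$ form a reduced root system.

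We recall the following results of Harish-Chandra and Silberger (see \cite[\S1]{He} and \cite[\S3]{So}). The $\alpha$ for which $j_\alpha$ is not constant form a root system $\Psi$. There is a unitary extension $\sigma_0$ of $\sigma$, fixed by $W(\Psi)$, such that for $\alpha\in\Psi$
\begin{equation}\label{Eq:c}
j_\alpha=\mathrm{const}\cdot c_\alpha c_{-\alpha},\qquad
c_\alpha=\frac{(1-q_\alpha^{-1}X_\alpha)(1+q_{\alpha*}^{-1}X_\alpha)}{1-X_\alpha^2},\qquad X_\alpha(\mu)=(\mu/\sigma_0)(h_\alpha).
\end{equation}
Here $q_\alpha>1$ and $q_\alpha\ge q_{\alpha*}\ge1$ are constant on $W(\Psi)$-orbits. The poles of $j_\alpha$ are fixed by $s_\alpha$. One has $q_{\alpha*}>1$ only if $h_\alpha$ is short in a component of type $B_n$, $n\geq 1$. For $\alpha\notin\Psi$ put $c_\alpha=1$.

The \emph{zero monomials} of $\alpha\in\Psi$ are $\gamma_\alpha=q_\alpha^{-1}X_\alpha$ and, if $q_{\alpha*}>1$, also $-q_{\alpha*}^{-1}X_\alpha$. The \emph{pole monomial} is $X_\alpha$ if $q_{\alpha*}=1$, and $X_\alpha^2$ otherwise. These functions are determined by the divisor of $j_\alpha$. Hence $c_\alpha$ does not depend on $\sigma_0$, and the stabilizer of $\sigma$ in $W$ permutes the monomials of each kind. That stabilizer contains the stabilizer of $\lambda_\Omega$, by the choice of $\Omega_0$.

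Let $\alpha\in\Delta_M$ and $\omega\in\bX$. The rank one induction of $\lambda_\omega$ contains a character, so $j_\alpha(\lambda_\omega)=0$. The complementary series $1<X_\alpha<q_\alpha$ has bounded matrix coefficients, which gives $q_\alpha\le|X_\alpha(\lambda_\omega)|$. So equality holds. After changing $\sigma_0$ if $q_\alpha=q_{\alpha*}$, we have $X_\alpha(\lambda_\omega)=q_\alpha$. A positive root is conjugate to a simple root in its support, and therefore
\begin{equation}\label{Eq:M}
\gamma_\alpha(\lambda_\omega)=1\quad(\alpha\in\Delta_M),\qquad \gamma_\alpha(\lambda_\omega)>1\quad(\alpha\in\Phi_M^+\setminus\Delta_M).
\end{equation}

For $I\subset\Phi\setminus\Phi_M$ define rational functions of $\omega\in\bX$ by
\[
c(I)=\prod_{\alpha\in I}c_\alpha(\lambda_\omega),\qquad j(I)=\prod_{\alpha\in I}j_\alpha(\lambda_\omega),\qquad j=j(\Phi_N).
\]
Up to a power of $p$, one has $J_{P|\bar P}J_{\bar P|P}=j$.

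\subsection{The Two Conditions}
For each reflection $s\in W_\Omega$ of $\Lambda$, let $\beta_s$ generate $(1-s)\Lambda$. The $\pm\beta_s$ form a root system. Let $m_\Omega$ be the index of the image of $\Lambda$ in its weight lattice, and put $\mathfrak d=\prod_s(1-e^{\beta_s})$.
\begin{itemize}
\item[$(\mathbf C)$] None of the functions $c(I_w)$ and $c(\bar I_w)$, $w\in W^M$, vanishes along a wall.
\item[$(\mathbf R)$] The group $W_\Omega$ is generated by reflections, $m_\Omega\ne0$ in $k$, and $j$ has a pole along every wall on which $\mathfrak d$ vanishes.
\end{itemize}

\section{The Method}\label{Sec:Method}

This section proves the following two theorems.

\begin{Thm}\label{Thm:A}
For any connected reductive $G$, any $P$ and any $\Omega$, the following are equivalent:
\begin{enumerate}
\item $i_P\Omega$ is irreducible.
\item $i_P\widetilde\Omega$ is irreducible over $\C$ for every lift $\widetilde\Omega$ of $\Omega$.
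\item $(\mathbf C)$ and $(\mathbf R)$ hold.
\end{enumerate}
\end{Thm}

\begin{Thm}\label{Thm:B}
Let $G$ be split. Assume that $(\mathbf R)$ holds and that $c(\Phi_N)$ vanishes along no wall. Then $i_P\Omega$ has a unique irreducible subrepresentation. It is a quotient of $i_{\bar P}\Omega$ and has multiplicity one in $i_P\Omega$.
\end{Thm}

\subsection{Part I - Jacquet Modules}
Let $\bO:M\to R^\times$ be the universal twist of $\Omega_0$, let $\bl$ be its leading exponent and let $J=J_{P|\bar P}$. Let $\cM_P$ and $\cM_{\bar P}$ be the normalized Jacquet modules of $i_P\bO$ and $i_{\bar P}\bO$ along $B$. The Bruhat filtration shows that both are free over $R$, with graded pieces $w\bl$, $w\in W^M$. These characters are distinct on the center of $M_0$, so the modules are their direct sum over $\operatorname{Frac}R$. Over $R$, the modules decompose according to the fibers of $w\mapsto w\lambda_\Omega$.

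The first lemma refines the usual proof of the rationality of $J$ in \cite{Wa,Da}.

\begin{Lem}\label{Lem:socle}
Let $\theta\in R[M_0]$ satisfy $(w\bl)(\theta)=0$ for all $1\ne w\in E_\Omega$, and let $d=\bl(\theta)$. Then $dJ$ is defined over $R$. The image of its reduction $\cJ:i_{\bar P}\Omega\to i_P\Omega$ lies in every non-zero subrepresentation of $i_P\Omega$.
\end{Lem}

\begin{proof}
For each $w\in W^M\setminus E_\Omega$ choose $m$ with $w\lambda_\Omega(m)\ne\lambda_\Omega(m)$, and multiply $\theta$ by $[m]-w\bl(m)$. This changes $d$ by a unit. So we may assume that $\theta$ kills $w\bl$ for all $1\neq w\in W^M$.

Evaluation at $1$ gives a $\bl$-eigenfunctional $\epsilon$ on $\cM_P$. A function $f$ supported on $\bar PN$ with $\int_Nf=1$ gives a $\bl$-eigenvector $v\in\cM_{\bar P}$. It is part of a basis, and $\epsilon(Jv)=1$. Hence
\[
\theta x=d\,\epsilon(Jx)\,v\quad(x\in\cM_{\bar P}),\qquad \theta y=\epsilon(y)\,dJv\quad(y\in\cM_P).
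\]
By the first formula $d\,\epsilon\circ J$ takes values in $R$. Applying this to translates shows that $dJ$ is defined over $R$.

Let $0\ne\tau\subset i_P\Omega$. Then $\epsilon$ is non-zero on $\tau$, so by the second formula the Jacquet module of $\tau$ contains $\cJ v$. Thus the average of $\cJ f$ over any large compact open subgroup $U_0\subset U$ lies in $\tau$. Take $U_0=(U_0\cap M)(U_0\cap N)$. The average of $f$ is supported on $\bar PN$, and on $N$ it is a non-zero multiple of the characteristic function of $U_0\cap N$. Its $P$-translates span all functions supported on $\bar PN$, and these generate $i_{\bar P}\Omega$.
\end{proof}

In particular, $J$ is defined and non-zero at $\Omega$ when $E_\Omega=\{1\}$.

It follows that \emph{each $j(I)$ is elementary}. By \eqref{Eq:c} this is true up to a constant, which matters only if $k=\Fl$. Write $j_\alpha$ as a constant times a ratio of Laurent polynomials over $\cO$ with non-zero reductions. By generic irreducibility \cite{Da,DHKM}, the two rank one inductions are irreducible for a dense open set of $k$-valued unramified twists. On a smaller open set the two operators are defined and non-zero, so their composition is non-zero. Hence the constant is a unit.

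\begin{Lem}\label{Lem:det}
Let $E\subset W^M$ be a fiber of $w\mapsto w\lambda_\Omega$. The determinant of $J$ on the corresponding summands of $\cM_{\bar P}$ and $\cM_P$ is $\prod_{w\in E}j(I_w)$, up to a unit of $R$.
\end{Lem}

\begin{proof}
The operator $J$ is the restriction of $J_{B|B'}$. Put
\[
\epsilon_w(f)=(J_{w^{-1}Bw|B}f)(w^{-1}),\qquad \bar\epsilon_w(f)=(J_{w^{-1}Bw|B'}f)(w^{-1}).
\]
No root of $M$ is crossed, so these are $w\bl$-eigenfunctionals on $\cM_P$ and $\cM_{\bar P}$ with values in $\operatorname{Frac}R$. On the $w$-th step of the Bruhat filtration, each is the integral over the cell, which identifies the graded piece with $R$. So both families are triangular with unit diagonal in bases adapted to the filtrations. The product formula gives $\epsilon_w\circ J=j(I_w)\bar\epsilon_w$ up to a power of $p$.
\end{proof}

\begin{Lem}\label{Lem:dom}
Let $M$ be a maximal Levi subgroup of $L$, and let $\omega\in\bX$ be dominant or unitary relative to $P\cap L$. Then $E_\omega\cap W_L=W_\omega\cap W_L$. This group has order at most $2$, and it is trivial in the dominant case.
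\end{Lem}

\begin{proof}
Let $\eta$ be a vector in the span of $\Phi_L$ that is orthogonal to $\Phi_M$ and positive on $\Phi_N\cap\Phi_L$. An element $w\in E_\omega\cap W_L$ fixes $s\eta-\rho_M$, where $s\geq0$ and $\rho_M$ is the real part of $\delta_{B\cap M}^{1/2}$. Hence
\[
0\le(w\rho_M,\eta)=s(w\eta-\eta,\eta)\le0 .
\]
Thus $w\Phi_M^+=\Phi_M^+$ and $w\eta=\pm\eta$. If $s>0$, then $w\eta=\eta$ and $w=1$.
\end{proof}

\subsection{Part II - A Geometric Model}
To each irreducible component of $\{h_\alpha\mid\alpha\in\Psi\}$ we attach a split group, with character lattice spanned by that component, and a representation $\mathbb V$. The ground field is $\overline{\mathbb F}_3$ in type $G_2$ and $\overline{\mathbb F}_2$ otherwise.
\begin{itemize}
\item If some $q_{\alpha*}>1$, take $Sp_{2n}$ and $\mathbb V=\wedge^2\mathrm{std}\oplus\mathrm{std}\oplus\mathrm{std}$. Omit the first summand if $n=1$.
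\item Otherwise take the adjoint group, with Lie algebra $\mathfrak g$. If it is simply laced, let $\mathbb V=\mathfrak g$. If not, the short root spaces generate an ideal $\mathfrak g_s$, which in these characteristics contains no long root space. Let $\mathbb V=\mathfrak g_s\oplus\mathfrak g/\mathfrak g_s$.
\end{itemize}
Add to the group one factor $\mathbb G_m$ for each summand, acting on it by scalars. Call the result $\mathcal G$, with maximal torus $\cT$. We send $h_\alpha$ to $X_\alpha$, and each scaling character to the appropriate constant $q_\alpha^{-1}$ or $-q_{\alpha*}^{-1}$. This associates a function $\gamma(\mu)$ with every $\gamma\in X^*(\cT)$, compatibly with $W(\Psi)$. The roots of $\mathcal G$ then correspond bijectively to the pole monomials. The weights of $\mathbb V$, other than the scaling characters themselves, have multiplicity one and correspond bijectively to the zero monomials. We say that such a root or weight lies \emph{over} the corresponding $\alpha$.

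For reducible $\Psi$ we take the formal product over the components. Every geometric construction below is performed in each factor separately. Dimensions are then added, and characters and point-counting polynomials are multiplied. So the factors need not have the same characteristic.

Let $D\subset\cT$ be the diagonalizable group scheme cut out by all $\gamma$ with $\gamma(\lambda_{\Omega_0})\equiv1$. The \emph{model at $\Omega$} is the reductive group $H=Z_{\mathcal G}(D)^\circ$ acting on $V=\mathbb V^D$. The values of $s_\alpha\mu/\mu$ are powers of the pole monomial of $\alpha$ at $\mu$, so $W(H)$ fixes $\lambda_\Omega$. The model at a complex point $\omega\in\bX$ is defined in the same way by the condition $\gamma(\lambda_\omega)=1$, and we write $D_\omega$ for its group.

In a model we use the following notations.
\begin{itemize}
\item $\cB\supset\cT$, $\cN$ and $\bar\cN$ are the subgroups of $H$ whose roots lie over $\Phi^+$, $\Phi_N$ and $\Phi_{\bar N}$. The corresponding subspaces of $V$ are $V^+$, $V_N$ and $V_{\bar N}$.
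\item $\cB_w$ and $V_w^+$ are defined likewise by $w^{-1}\Phi^+$.
\item $\ee$ is the sum of vectors of weights $\gamma_\alpha$, $\alpha\in\Delta_M$. For $w$ fixing $\lambda_\Omega$, $\ee_w$ is the sum of vectors of weights $w\gamma_\alpha$.
\item $A$ is the stabilizer of $\ee$ in $\cT$. It is a torus, because the $\gamma_\alpha$ are part of a basis of $X^*(\cT)$.
\end{itemize}

Consider three linear forms on $X^*(\cT)$. The first is $\kappa_0(\gamma)=\log|\gamma(\lambda_\omega)|$ for any unitary $\omega\in\bX$. The second, $\eta$, is a cocharacter coming from a linear form on $X$ that is zero over $\Phi_M$ and positive over $\Phi_N$. The third is the total degree in the scaling characters with values $-q_{\alpha*}^{-1}$. Choose a cocharacter $\kappa$ of $A$ whose sign on each root and weight is that of the first of these forms that is non-zero on it. Subscripts such as $V_{\ge0}$ refer to $\kappa$. By \eqref{Eq:M} and $q_{\alpha*}\le q_\alpha$:
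\begin{itemize}
\item $\kappa$ is non-zero on all roots, and positive on the roots over $\Phi_M^+$;
\item $\kappa$ is non-negative on the weights over $\Phi_M^+$;
\item $V_0$ is spanned by the summands of $\ee$, so $\cT\ee$ is open in $V_0$.
\end{itemize}

The next argument is the familiar norm inequality of Kempf's theory of instability.

\begin{Lem}\label{Lem:norm}
If $w\in W$ fixes $\lambda_\Omega$ and $\ee_w\in V_{\ge0}$, then $w\in W_\Omega$ and $\ee_w\in\cT\ee$.
\end{Lem}

\begin{proof}
Identify $\log\delta_{B\cap M}^{-1/2}$ with a vector $\varrho=\sum_{\alpha\in\Delta_M}a_\alpha h_\alpha$, $a_\alpha>0$, by means of an invariant scalar product. For $\alpha\in\Delta_M$ we have
\[
0\le\kappa_0(w\gamma_\alpha)=(\varrho,wh_\alpha)-(\varrho,h_\alpha).
\]
Summing with the weights $a_\alpha$ gives $(\varrho,w\varrho)\ge(\varrho,\varrho)$. So $w\varrho=\varrho$, and all these inequalities are equalities. It follows that $\eta(wh_\alpha)\ge0$, whereas $\sum a_\alpha\eta(wh_\alpha)=\eta(\varrho)=0$. Thus $w$ preserves $\Phi_M$ and fixes $\varrho$, so $w\in W_\Omega$. Since $w$ then fixes $\lambda_{\Omega_0}$, it permutes the $\gamma_\alpha$, $\alpha\in\Delta_M$.
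\end{proof}

\subsection{Part III - Reducibility Tests}
Recall that over $\C$ the length of $i_P\omega$ does not depend on $P$ \cite[Lemma 5.4]{BDK}.

Fix a wall $Y$ and a general point $\omega\in Y$, and use the model at $\omega$. By \eqref{Eq:M}, $\cB=\cT\cN$ and $V=V_N\oplus V_0\oplus V_{\bar N}$. Put $o(I)=\ord_Yc(I)$. This is the number of weights of $V$ over $I$ minus the number of roots of $H$ over $I$. Let $z$ and $\bar z$ be the dimensions of the stabilizers of $\ee$ in $\cN$ and $\bar\cN$. Then
\begin{equation}\label{Eq:n}
n=o(\Phi_N)+z,\qquad \bar n=o(\Phi_{\bar N})+\bar z
\end{equation}
are the codimensions of the closed orbits $\cN\ee\subset\ee+V_N$ and $\bar\cN\ee\subset\ee+V_{\bar N}$.

\begin{Prop}\label{Prop:wall}\leavevmode
\begin{enumerate}
\item If $n=\bar n=0$, then $(\mathbf C)$ holds along $Y$.
\item Let $Y$ be unitary, and assume that $j$ has a pole along $Y$ if $W_\omega\ne1$. Then $n=\bar n=0$ and $\ord_Yj=-2(|W_\omega|-1)$.
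\item Let $Y$ be anti-dominant. Then $z=0$. If $(\mathbf C)$ holds along $Y$, or if $i_P\omega$ is irreducible, then $n=\bar n=0$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) If $n=0$, the action map $\cN\times^{\cN\cap\cB_w}(\ee+V_N\cap V_w^+)\to\ee+V_N$ is surjective. Comparing dimensions gives $o(I_w)\le0$. The same argument applies to $\bar I_w$.

(2) Consider the projective variety
\[
\cF=\{g\cB\in H/\cB\mid \ee\in gV^+\}.
\]
Its $\eta$-fixed points are the $w^{-1}\cB$ with $w\in E_\omega\cap W(H)$. The stabilizer of $\ee$ in $\bar\cN$ embeds in $\cF$. A torus acting linearly on a projective variety of dimension at least $1$, or at least $2$, has at least $2$, or at least $3$, fixed points \cite[\S25.2]{Hu}. So Lemma \ref{Lem:dom} gives
\begin{equation}\label{Eq:z}
\bar z\le|W_\omega|-1\qquad\text{if $Y$ is dominant or unitary.}
\end{equation}
For unitary $Y$ the same bound holds for $z$. On unitary characters $j$ is a positive multiple of $J^*J$, and $\epsilon(Jv)=1$. Hence $\ord_Yj$ is even and non-positive, so by assumption it is at most $-2(|W_\omega|-1)$. Both claims follow from $0\le n+\bar n=\ord_Yj+z+\bar z$.

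(3) Here $W_\omega=1$, and \eqref{Eq:z} for $\bar P$ gives $z=0$. Thus $n=o(\Phi_N)$. We first claim that \emph{if $n=0$, then}
\begin{equation}\label{Eq:count}
\sum_{w\in E_\omega}t^{-o(I_w)}=\sum_{w\in E_\omega}t^{\bar n-o(\bar I_w)} .
\end{equation}

If $n=0$, then $\cB\ee$ is dense in $V^+$. The set $HV_{\ge0}$ is closed, because $V_{\ge0}$ is stable under a Borel subgroup. Hence $V^+\subset\overline{H\ee}\subset HV_{\ge0}$. For $w\in E_\omega$, the flags whose translate of $V_{\ge0}$ contains $\ee_w$ therefore form a non-empty projective variety. It is stable under the regular cocharacter $w\eta$, so it contains a $\cT$-fixed point. Thus $\ee_{uw}\in V_{\ge0}$ for some $u\in W(H)$, and $uw=1$ by Lemma \ref{Lem:norm}. So $E_\omega\subset W(H)$.

Let $w\in E_\omega$ and $x\in\ee+V_{\bar N}\cap V_w^+$. Then $x\in\overline{H\ee}$, and $\eta^{-1}$ contracts $x$ to $\ee$. So $x\in H\ee$. If the limit of a point under a cocharacter lies in its orbit, the two are conjugate under the associated unipotent radical \cite[Theorem 3.3]{BMRT}. Therefore
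\[
\ee+V_{\bar N}\cap V_w^+\subset\bar\cN\ee,\qquad\text{and also}\qquad \ee+V_N\cap V_w^+\subset\cN\ee .
\]

Now count the points of $\cF$ over a field with $t$ elements, using Bruhat cells as in \cite{DLP}. The cell $\bar\cN w^{-1}\cB$ meets $\cF$ only if $w\in E_\omega$. The stabilizer of $\ee$ in $\bar\cN$ is contracted by $\eta^{-1}$, so it is connected. By Lang's theorem, there are $t^{\bar z+\dim V_{\bar N}\cap V_w^+}$ rational elements $u\in\bar\cN$ with $u\ee\in V_w^+$. Dividing by the order of $\bar\cN\cap\cB_w$, we find $t^{\bar n-o(\bar I_w)}$ points of $\cF$ in this cell. In the same way there are $t^{n-o(I_w)}$ points in the cell $\cN w^{-1}\cB$. This proves \eqref{Eq:count}.

Assume $(\mathbf C)$ along $Y$. Then $0\le n=o(\Phi_N)\le0$. The term $w=1$ on the left of \eqref{Eq:count} is $1$, so $\bar n=o(\bar I_w)\le0$ for some $w$.

Assume instead that $i_P\omega$ is irreducible. Multiply $J$ by the power of an equation of $Y$ that makes it regular and non-zero at $\omega$. It is then surjective, hence bijective on Jacquet modules. By Lemma \ref{Lem:det} at $\omega$, the mean of
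\[
b(w)=o(I_w)-o(\bar I_w)=\ord_Yj(I_w)-o(\Phi_{\bar N})
\]
is the same on all fibers of $w\mapsto w\lambda_\omega$. We compare three fibers.
\begin{itemize}
\item The longest element of $W^M$ is alone in its fiber, by Lemma \ref{Lem:dom} for $\bar P$. The mean there is $o(\Phi_N)=n$.
\item Choose $\mu\in W\lambda_\omega$ with anti-dominant real part. Every $w\in W$ with $w\lambda_\omega=\mu$ makes all weights of $V$ positive, and in particular lies in $W^M$. These $w$ form a union of cosets of $W(H)$, so each root of $H$ is made negative by half of them. As $\dim\cN=\dim\bar\cN$, the mean is $0$. Hence $n=0$.
\item By \eqref{Eq:count}, differentiated at $t=1$, the mean on $E_\omega$ is $-\bar n$. Hence $\bar n=0$.\qedhere
\end{itemize}
\end{proof}

The following is the classical argument of Knapp and Stein.

\begin{Lem}\label{Lem:KS}
Let $\omega\in\bX$ and let $i_P\omega$ be irreducible. Then $W_\omega$ is generated by reflections $s$ such that $j$ has a pole along the component through $\omega$ of the fixed locus of $s$.
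\end{Lem}

\begin{proof}
The group $W_\omega$ lies in the Weyl group of the Levi subgroup that centralizes the real part of $\omega$. Changing $P$ and inducing in stages, we may assume that $\omega$ is unitary. Call a Levi subgroup $L$ in which $M$ is maximal \emph{polar} if $j(\Phi_N\cap\Phi_L)$ has a pole at $\omega$. By Lemmas \ref{Lem:socle} and \ref{Lem:dom} for $L$, the reflection attached to a polar $L$ belongs to $W_\omega$. The group $W_\omega$ permutes the corresponding hyperplanes.

If these reflections do not generate $W_\omega$, there is $1\ne w\in W_\omega$ such that no polar hyperplane separates $P$ from $P'=w^{-1}Pw$. Each corank one factor $J_L$ of $J_{P'|P}$ is rational in one variable, and $J_L^*J_L$ is bounded on unitary characters near $\omega$. So $J_{P'|P}$, and with it the functional $\epsilon_w$, is regular at $\omega$. This gives an endomorphism $T$ of $i_P\omega$ with $(Tf)(1)=\epsilon_w(f)$. It is not scalar, since $\epsilon_w(f)\ne0$ for some $f$ that vanishes on $P$. This contradicts irreducibility.
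\end{proof}

\begin{proof}[Proof of $(1)\Rightarrow(2)\Rightarrow(3)$ in Theorem \ref{Thm:A}]
By Burnside's theorem, irreducibility means that for every open pro-$p$ subgroup the Hecke algebra surjects onto the endomorphisms of the fixed vectors. For each such subgroup this is the non-vanishing of a minor. So irreducibility passes from $\Omega$ to its lifts, and from a lift to the general points of any wall through it.

Assume (2). Lemma \ref{Lem:KS} at $\Omega_0$ shows that $W_\Omega$ is generated by reflections. If $k=\Fl$, apply it to the unramified twists of $\Omega_0$ by characters of $\ell$-power order. With Lemma \ref{Lem:refl}(1), this gives $\ell\nmid m_\Omega$. Applied to general points of walls, it gives the required poles of $j$. So $(\mathbf R)$ holds. Now $(\mathbf C)$ follows from Proposition \ref{Prop:wall}, with $P$ and $\bar P$ exchanged for dominant walls.
\end{proof}

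\subsection{Part IV - Irreducibility Test}
We now use the model at $\Omega$.

\begin{Prop}\label{Prop:theta}
There is $\theta_0\in\cO[M_0]$ such that $(w\bl)(\theta_0)=0$ for $w\in E_\Omega\setminus W_\Omega$, the function $\bl(\theta_0)$ is elementary, and for every wall $Y$
\[
\ord_Y\bl(\theta_0)=\begin{cases}o(\Phi_N)+\bar z&\text{if $Y$ is anti-dominant,}\\0&\text{otherwise.}\end{cases}
\]
\end{Prop}

\begin{proof}
\textbf{A subvariety.}
Let $\widetilde V=\{(g\cB,x)\mid x\in gV^+\}$, a vector bundle over $H/\cB$. Let $\bar{\mathcal U}$ be the unipotent radical of the Borel subgroup opposite to $\cB$. Then $\bar{\mathcal U}_{>0}\subset\bar\cN$. Let $Z$ be the reduced stabilizer of $\ee$ in $\bar{\mathcal U}_{>0}$, with Lie algebra $\mathfrak z$. In root coordinates on $\bar{\mathcal U}_{>0}$, choose a coordinate subspace $S$ whose tangent space is complementary to $\mathfrak z$. The point $1$ is isolated in $S\cap Z$, and $\kappa$ contracts this set to $1$. So $S\cap Z=\{1\}$.

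Let $\Xi\subset\widetilde V$ be the closure of
\[
\{(s\cB,sx)\mid s\in S,\ x\in V^+_{\ge0}\}.
\]
It is $\cT$-stable and lies over $V_{\ge0}$. We claim that
\begin{equation}\label{Eq:supp}
(g\cB,y)\in\Xi\ \text{ and }\ y\in\cT\ee\quad\Longrightarrow\quad g\cB=\cB .
\end{equation}
Indeed, if $sx=\ee$, then $x=s^{-1}\ee\in V^+\cap(\ee+V_{\bar N})$. So $x=\ee$ and $s=1$. The map $S\times V^+_{\ge0}\to V_{\ge0}$ is a morphism of cones over $V_0$, graded by $\kappa$. We have just seen that over $\cT\ee$ the preimage of the zero section is the zero section. By the graded Nakayama lemma, the map is finite over the open subset $\cT\ee+V_{>0}$ of $V_{\geq0}$. So taking the closure adds no points over this subset, and \eqref{Eq:supp} follows.

\textbf{The element.}
For a representation $\mathcal E$ of a torus, put $\langle\mathcal E\rangle=\prod(1-e^{-\gamma})$, the product over its weights. For $u\in W(H)$, let $\phi_u\in\Z[X^*(\cT/D)]$ be the restriction of $[\cO_\Xi]\in K^{\cT/D}(\widetilde V)$ to the point $(u\cB,0)$. Let $\mathfrak h$ be the Lie algebra of $H$, and put
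\[
\theta_0=\sum_{u\in W(H)}u^{-1}\left(\frac{\phi_u}{\langle\mathfrak h_{<0}\rangle}\right).
\]
For a root $r$, the points $u\cB$ and $us_r\cB$ are joined by an invariant curve of weight $ur$. Hence $\phi_u\equiv\phi_{us_r}$ modulo $1-e^{ur}$. The reflection $s_r$ multiplies a Weyl denominator by $-1$ times a power of $e^r$. So the poles along $1-e^r$ of the terms $u$ and $us_r$ cancel, and $\theta_0\in\Z[X^*(\cT/D)]$.

Each $\gamma\in X^*(\cT/D)$ gives a function $\mu\mapsto a\mu(m)$ with $a\in\cO^\times$ and $m\in M_0$. Replacing $e^\gamma$ by $a[m]$, we view $\theta_0$ as an element of $\cO[M_0]$.

\textbf{Its values.}
Let $w\in E_\Omega$. By \eqref{Eq:M}, no denominator in the sum vanishes at $w\bl$. The point $(u\cB,\ee_{uw})$ lies in $\widetilde V$. Suppose that it is not in $\Xi$. Restrict $[\cO_\Xi]$ first to the fiber over $u\cB$, and then to the $\cT$-orbit of this point. We find that $\phi_u$ lies in the ideal generated by the $1-e^{uw\gamma_\alpha}$, $\alpha\in\Delta_M$. So the term $u$ vanishes at $w\bl$.

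If the point is in $\Xi$, then Lemma \ref{Lem:norm} gives $uw\in W_\Omega$, and \eqref{Eq:supp} gives $u=1$. Therefore $(w\bl)(\theta_0)=0$ for $w\notin W_\Omega$, and only $u=1$ contributes to $\bl(\theta_0)$.

In the chart $\bar{\mathcal U}\times V^+$ of $\widetilde V$, the variety $\Xi$ is the linear subspace $S\times V^+_{\ge0}$. Evaluation at $\bl$ factors through restriction to $A$. The factors over $\Phi_M$ cancel, and we obtain
\[
\bl(\theta_0)=\bl\left(\frac{\langle(V_N)_{<0}\rangle\,\langle\mathfrak z\rangle}{\langle(\operatorname{Lie}\cN)_{<0}\rangle}\right).
\]
This function is elementary. Consider a root or weight over $\Phi_N$ that equals $1$ on a wall $Y$. It has $\kappa<0$ exactly when $Y$ is anti-dominant. The same holds over $\Phi_{\bar N}$ with $\kappa>0$. So the order along $Y$ is zero unless $Y$ is anti-dominant. In that case it is $o(\Phi_N)+\dim\mathfrak z^{D_\omega}$ for general $\omega\in Y$. The fixed locus of the diagonalizable group $D_\omega\subset A$ on the smooth group $Z$ is smooth. Hence $\dim\mathfrak z^{D_\omega}=\dim Z^{D_\omega}=\bar z$.
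\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{Thm:A}]
Assume $(\mathbf R)$. If $m\in M_0$ maps to $x\in\Lambda$ and $w\in W_\Omega$, then $w\bl$ takes the value $e^{w^{-1}x}$ on $\lambda_{\Omega_0}(m)^{-1}[m]$. Also, $(1-e^{m_\Omega\beta})/(1-e^\beta)$ is a unit of $R$. So Lemma \ref{Lem:refl}(2) gives $\xi\in R[M_0]$ with $\bl(\xi)=\mathfrak d$ and $(w\bl)(\xi)=0$ for $1\ne w\in W_\Omega$.

Lemma \ref{Lem:socle} applies to $\theta=\theta_0\xi$, with $d=\bl(\theta_0)\mathfrak d$. Exchanging $P$ and $\bar P$ gives $\bar d$ such that $\bar dJ_{\bar P|P}$ is defined over $R$. Up to a unit, the composition of the two operators is the elementary function $d\bar dj$. We compute its order along a wall $Y$ with general point $\omega$, using $\ord_Y\mathfrak d=|W_\omega|-1$.
\begin{itemize}
\item If $Y$ is unitary, the order is $2(|W_\omega|-1)+\ord_Yj$. This is $0$ by Proposition \ref{Prop:wall}(2).
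\item If $Y$ is anti-dominant, the order is $2o(\Phi_N)+o(\Phi_{\bar N})+\bar z=2n+\bar n$. This is $0$ by $(\mathbf C)$ and Proposition \ref{Prop:wall}(3).
\item The dominant case is symmetric.
\end{itemize}
So $d\bar dj$ is a unit and $\cJ$ is surjective. By Lemma \ref{Lem:socle}, $i_P\Omega$ is irreducible.
\end{proof}

\subsection{Part V - Irreducible Subrepresentations}
We first simplify $(\mathbf C)$ when $G$ is split, or quasi-split of type $E_6$. The rank one calculations then take place in $SL_2$ over $F$ or over a quadratic extension. They give
\[
c(I)=L(0,\hat{\mathfrak g}_I)/L(1,\hat{\mathfrak g}_I).
\]
Here $\hat{\mathfrak g}_I$ is the sum of the root spaces over $I$ in the complex dual Lie algebra, and the Weil group acts through the parameter of $\lambda_\omega$.

Let $\hat\ee$ be the regular nilpotent element of the dual Levi subalgebra given by a pinning. As in \cite{BC}, write $\hat{\mathfrak n}=\hat{\mathfrak g}_{\Phi_N}=\bigoplus_d\tau_d\otimes S_d$. Here $S_d$ is the $d$-dimensional irreducible module of the associated $\mathfrak{sl}_2$, and the Weil group acts on $\tau_d$ through the parameter of $\omega$. The product telescopes:
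\begin{equation}\label{Eq:strings}
c(\Phi_N)=\prod_d L\left(\tfrac{1-d}2,\tau_d\right)\Big/L\left(\tfrac{1+d}2,\tau_d\right).
\end{equation}
There is no further cancellation, since the zeros are anti-dominant and the poles are not.

As a module over $\operatorname{ad}\hat\ee$, the space $\hat{\mathfrak g}_{I_w}$ is a quotient of $\hat{\mathfrak n}$. We have $c(I_w)=L(0,\ker\operatorname{ad}\hat\ee)/L(1,\operatorname{coker}\operatorname{ad}\hat\ee)$, and this cokernel is a quotient of $\hat{\mathfrak n}/[\hat\ee,\hat{\mathfrak n}]$. So \emph{for these groups every zero of $c(I_w)$ is a zero of $c(\Phi_N)$}. The same holds for $\bar N$.

\begin{proof}[Proof of Theorem \ref{Thm:B}]
By the preceding paragraph, $(\mathbf C)$ holds along all non-dominant walls. Take $d$ and $\bar d$ as in Part IV. We show that the determinant of $dJ$ on the summands indexed by $E_\Omega$ is a unit. It is elementary by Lemma \ref{Lem:det}. It has order zero along non-dominant walls, because $d\bar dj$ does. Along a dominant wall $Y$, $d$ has order zero, so it remains to prove
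\begin{equation}\label{Eq:sum}
\sum_{w\in E_\Omega}\ord_Yj(I_w)=0 .
\end{equation}

For this we use the complex model $\mathcal G=\hat G\times\C^\times$, $\mathbb V=\hat{\mathfrak g}$. Let $D$ be cut out by the characters $(x,a)\in X\oplus\Z$ of its maximal torus for which $(\lambda_\Omega\circ x)\nu^a$ is the trivial character of $F^\times$. Define $D_\omega\supset D$ likewise for general $\omega\in Y$. This time let $H$ be the full centralizer of $D$, so that its Weyl group is the stabilizer of $\lambda_\Omega$.

By \eqref{Eq:strings} and the hypothesis, $D$ has no invariants in $\hat{\mathfrak n}/[\hat\ee,\hat{\mathfrak n}]$, viewed as a subquotient of $\mathbb V$. Since $\hat\ee$ is regular in the Levi subalgebra, it follows that $\cB\hat\ee$ is dense in $V^+$. Thus $\cF=\{g\cB\mid\hat\ee\in gV^+\}$ is the fiber of $\widetilde V\to\overline{H\hat\ee}$ over a point of the open orbit. It is therefore smooth and projective, and so is $\cF^{D_\omega}$. The $\eta$-fixed points of the latter are the $w^{-1}\cB$, $w\in E_\Omega$.

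Let $t_w^+$ and $t_w^-$ be the numbers of positive and negative $\eta$-weights on the tangent space of $\cF^{D_\omega}$ at $w^{-1}\cB$. Comparing the tangent spaces of $\widetilde V$ gives
\[
t_w^+=t_1^+-o(I_w),\qquad t_w^-=t_1^-+o(-I_w).
\]
By Lemma \ref{Lem:dom}, the component through $\cB$ has only one fixed point, so $t_1^\pm=0$. Hence $\ord_Yj(I_w)=t_w^--t_w^+$. Both multisets $\{t_w^\pm\}$ compute the Betti numbers of $\cF^{D_\omega}$ \cite{BB}. They are therefore equal, which proves \eqref{Eq:sum}.

So $\cJ\ne0$, and by Lemma \ref{Lem:socle} its image is the unique irreducible subrepresentation of $i_P\Omega$. Its Jacquet module contains every occurrence of $\lambda_\Omega$, so it has multiplicity one.
\end{proof}

\section{Degenerate Principal Series of the Forms of $E_6$}\label{Sec:E6}

\subsection{The Groups of Type $E_6$}
Let $G$ be simply-connected of type $E_6$. Number the simple roots as in Bourbaki, with fundamental weights $\varpi_i$. There are three kinds of such groups over $F$.
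\begin{itemize}
\item The split group has maximal parabolic subgroups $P_1,\dots,P_6$.
\item The quasi-split group attached to a separable quadratic extension $K/F$ has relative type $F_4$. Its maximal parabolic subgroups are $P_2$, $P_4$, $P_{1,6}$ and $P_{3,5}$.
\item The non-split inner form has relative type $G_2$. Its maximal parabolic subgroups are $P_2$ and $P_4$.
\end{itemize}
For $P=P_i$ or $P_{i,i'}$, put $I_P(\chi)=i_P(\chi\circ\varpi_i)$. Here $\chi$ is a $k$-valued character of $F^\times$ or of $K^\times$, respectively. This gives all characters of $M$, except for $P_4$ in the inner form, whose anisotropic factors have further characters. Let $\varepsilon$ be the quadratic character of $K/F$. For a character $\chi$ of $K^\times$, let $\chi_F$ be its restriction to $F^\times$ and $\chi^c$ its Galois conjugate.

\subsection{The Reducibility Points}

\begin{Thm}\label{Thm:E6}
Let $k=\C$, or $k=\Fl$ for any $\ell\ne p$. Then $I_P(\chi)$ is reducible if and only if $\chi$ or $\chi^{-1}$ satisfies one of the relations in the following table.
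\begin{center}\upshape
\begin{tabular}{|l|c|l|}\hline
$G$ & $P$ & relations\\ \hline
split & $P_1,P_6$ & $\chi=\nu^3,\ \nu^6$\\
 & $P_2$ & $\chi=\nu^{5/2},\ \nu^{7/2},\ \nu^{11/2}$;\quad $\chi^2=\nu$\\
 & $P_3,P_5$ & $\chi=\nu^{5/2},\ \nu^{7/2},\ \nu^{9/2}$;\quad $\chi^2=\nu^3$\\
 & $P_4$ & $\chi=\nu^{5/2},\ \nu^{7/2}$;\quad $\chi^2=\nu,\ \nu^2,\ \nu^3$;\quad $\chi^3=\nu^{3/2}$\\ \hline
quasi-split & $P_2$ & $\chi=\nu^{5/2},\ \varepsilon\nu^{7/2},\ \nu^{11/2}$;\quad $\chi^2=\nu$\\
 & $P_4$ & $\chi=\nu^{5/2},\ \varepsilon\nu^{5/2},\ \nu^{7/2}$;\quad $\chi^2=\nu,\ \varepsilon\nu^2,\ \nu^3$;\quad $\chi^3=\nu^{3/2}$\\
 & $P_{1,6}$ & $\chi=\nu_K,\ \nu_K^4$;\quad $\chi_F=\varepsilon\nu,\ \nu^4$;\quad $\chi_F=1$ with $\chi\ne1$\\
 & $P_{3,5}$ & $\chi=\nu_K^{3/2},\ \nu_K^{5/2}$;\quad $\chi_F=\varepsilon,\ \nu^2,\ \varepsilon\nu^2,\ \nu^3$;\\
 & & $\chi_F^2=\nu^2$;\quad $\chi^2\chi^c=\nu_K^{3/2}$\\ \hline
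inner & $P_2$ & $\chi=\nu^{7/2},\ \nu^{11/2}$;\quad $\chi^2=\nu$\\
 & $P_4$ & $\chi=\nu^{5/2},\ \nu^{7/2}$;\quad $\chi^2=\nu^3$;\quad $\chi\nu^{-1/2}$ has order $3$\\ \hline
\end{tabular}
\end{center}
Furthermore, $I_P(\chi)$ has a unique irreducible subrepresentation and $I_P(\chi^{-1})$ has a unique irreducible quotient, each of multiplicity one, in the following cases:
\begin{itemize}
\item $G$ is split and $\chi^{-1}$ satisfies none of the relations;
\item $G$ is the inner form, $k=\C$ and $\chi$ is arbitrary.
\end{itemize}
\end{Thm}

\begin{Remark}
For $k=\C$, the split rows are the reducibility points found in \cite{HS6}. The exceptional case of that paper, with three irreducible subrepresentations at a cubic character, has no counterpart for the inner form.
\end{Remark}

\begin{proof}
\textbf{Reducibility over $\C$.}
For the split and quasi-split groups we use \eqref{Eq:strings}. The decomposition of $\hat{\mathfrak n}$ is read off by counting the roots of each height and with given coefficients at the deleted nodes. A pair of conjugate roots contributes a representation induced from $K$. Writing $\tau[d,d',\dots]$ for $\tau\otimes(S_d\oplus S_{d'}\oplus\cdots)$, we find:
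\begin{center}
\begin{tabular}{|l|c|l|}\hline
split & $P_1,P_6$ & $\chi[5,11]$\\
 & $P_2$ & $\chi[4,6,10]+\chi^2[1]$\\
 & $P_3,P_5$ & $\chi[2,4,6,8]+\chi^2[5]$\\
 & $P_4$ & $\chi[2,2,4,4,6]+\chi^2[1,3,5]+\chi^3[2]$\\ \hline
quasi-split & $P_2$ & $\chi[4,10]+\varepsilon\chi[6]+\chi^2[1]$\\
 & $P_4$ & $\chi[2,4,6]+\varepsilon\chi[2,4]+\chi^2[1,5]+\varepsilon\chi^2[3]+\chi^3[2]$\\
 & $P_{1,6}$ & $(\Ind\chi)[1,7]+\chi_F[7]+\varepsilon\chi_F[1]$\\
 & $P_{3,5}$ & $(\Ind\chi)[2,4]+\chi_F[1,3,5]+\varepsilon\chi_F[3]+(\Ind\chi^2\chi^c)[2]+\chi_F^2[3]$\\ \hline
\end{tabular}
\end{center}
A term $\psi[d]$ violates $(\mathbf C)$ exactly when $\psi=\nu^{\pm(d+1)/2}$. The same holds for $(\Ind\psi)[d]$, with $\nu_K$ in place of $\nu$.

Condition $(\mathbf R)$ requires a pole of $j$ wherever $W_\Omega\ne1$, and unitary poles come only from terms with $d=1$. For $P_1,P_3,P_5,P_6$ the group $W_\Omega$ is always trivial. For $P_2$ and $P_4$ it is non-trivial when $\chi^2=1$, and the term $\chi^2[1]$ supplies the pole. For $P_{1,6}$ and $P_{3,5}$ it is non-trivial when $\chi\chi^c=1$, that is, when $\chi_F\in\{1,\varepsilon\}$. The pole is missing for $P_{1,6}$ when $\chi_F=1\ne\chi$, and for $P_{3,5}$ when $\chi_F=\varepsilon$.

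For the inner form put $[\psi]=L(0,\psi)^{-1}$. Consider the character $(\chi_2\circ\varpi_2)(\chi_4\circ\varpi_4)$ of $M_0$, a relative root $a\alpha_2+b\alpha_4$, and $\psi=\chi_2^a\chi_4^b$. A long root gives $SL_2(F)$, with factor $[\psi\nu]/[\psi]$. A short root gives $SL_2$ over a cubic division algebra, with factor $[\psi\nu^3]/[\psi]$. The leading exponent has $(\chi_2,\chi_4)=(\chi\nu^{9/2},\nu^{-3})$ for $P_2$, and $(\nu^{-1},\chi\nu^{1/2})$ for $P_4$. So the $c(I_w)$ are the initial partial products of
\begin{gather*}
P_2:\quad\frac{[\chi\nu^{11/2}]}{[\chi\nu^{9/2}]}\cdot\frac{[\chi\nu^{9/2}]}{[\chi\nu^{3/2}]}\cdot\frac{[\chi^2\nu]}{[\chi^2]}\cdot\frac{[\chi\nu^{3/2}]}{[\chi\nu^{-3/2}]}\cdot\frac{[\chi\nu^{-7/2}]}{[\chi\nu^{-9/2}]},\\
P_4:\quad\frac{[\chi\nu^{7/2}]}{[\chi\nu^{1/2}]}\cdot\frac{[\chi^3\nu^{3/2}]}{[\chi^3\nu^{1/2}]}\cdot\frac{[\chi^2\nu^3]}{[\chi^2]}\cdot\frac{[\chi^3\nu^{1/2}]}{[\chi^3\nu^{-1/2}]}\cdot\frac{[\chi\nu^{5/2}]}{[\chi\nu^{-1/2}]}.
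\end{gather*}
The $c(\bar I_w)$ are obtained by inverting $\chi$. Their zeros give the last two rows. Condition $(\mathbf R)$ holds because of the denominator $[\chi^2]$.

\textbf{Reducibility over $\Fl$.}
By Theorem \ref{Thm:A}, we must reduce the complex list modulo $\ell$. A solution of a listed relation lifts to a complex solution, namely a suitable unramified twist of its Teichm\"uller lift. The relations involving $\varepsilon$ for $\ell=2$ are a possible exception. In that case $\varepsilon=\nu=1$, and each of them implies a listed relation without $\varepsilon$.

Conversely, equalities survive reduction, so only two entries need comment. A non-trivial character of $K^\times/F^\times$ can reduce to $1$ only if $\ell=2$, or if $K$ is unramified and $\ell\mid q+1$. Then $\nu_K=1$, so $\chi=1$ is listed. A cubic character reduces to $1$ only if $\ell=3$. Then $\nu^{1/2}=\nu^{5/2}$, which is listed.

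\textbf{Subrepresentations.}
By duality it suffices to treat subrepresentations. For the split group, $(\mathbf R)$ always holds: $m_\Omega=1$, and the poles were found above. So Theorem \ref{Thm:B} applies.

For the inner form, the denominators displayed above show that the real part of $\lambda_\Omega$ is regular at every reducibility point except the cubic ones. There its stabilizer is generated by the reflection in a short root whose character $\psi$ is cubic. This reflection inverts $\psi$, so it does not fix $\lambda_\Omega$. Thus $\lambda_\Omega$ occurs once in the Jacquet module at every reducibility point. By Frobenius reciprocity it occurs in every irreducible subrepresentation, and the claim follows.
\end{proof}

\appendix
\section{Reflection Groups Acting on Lattices}\label{App}

Part (1) of the following lemma goes back to Steinberg \cite{St}.

\begin{Lem}\label{Lem:refl}
Assume that $W_\Omega$ is generated by reflections, and let $m=m_\Omega$.
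\begin{enumerate}
\item If a prime $\ell$ divides $m$, then some character of $\Lambda$ of $\ell$-power order has a stabilizer in $W_\Omega$ that is not generated by reflections.
\item There are $f_i,g_i\in\Z[\Lambda]$ such that $\sum_if_i\,w(g_i)$ equals $\prod_s(1-e^{m\beta_s})$ for $w=1$, and equals $0$ for all other $w\in W_\Omega$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $\Pi$ be the weight lattice. The kernel of $\operatorname{Hom}(\Pi,\C^\times)\to\operatorname{Hom}(\Lambda,\C^\times)$ contains an element $c$ of order $\ell$. For a Coxeter element $w$, the map $w-1$ is an isogeny of the first torus. So there is $\tilde y$ of $\ell$-power order with $w\tilde y=c\tilde y$. Its image $y$ is fixed by $w$. A reflection $s$ that fixes $y$ satisfies $y(\beta_s)=1$, so it also fixes $\tilde y$. Hence $w$ is not a product of such reflections.

(2) Let $\beta_1,\dots,\beta_r$ be simple roots, and choose $y_i\in\Lambda$ with $\langle y_i,\beta_j^\vee\rangle=m\delta_{ij}$. Let $\Lambda'$ be free on symbols $x_i,b_i$. Give it the root datum with simple roots $b_i$ and
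\[
\langle x_i,b_j^\vee\rangle=\delta_{ij},\qquad\langle b_i,b_j^\vee\rangle=\langle\beta_i,\beta_j^\vee\rangle .
\]
The associated complex group has a simply-connected derived group. Therefore the torus-equivariant $K$-theory of its flag variety is generated over $\Z[\Lambda']$ by homogeneous line bundles \cite[Proposition 1.6]{KL}. Express the class of the base point in this way and restrict to the fixed points. This gives the required identity in $\Z[\Lambda']$, with the Weyl denominator as the value at $w=1$. Now apply the equivariant map $x_i\mapsto y_i$, $b_i\mapsto m\beta_i$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} J. Antor, \emph{An exotic Springer correspondence for $F_4$}, preprint.
\bibitem{BC} D. Barbasch and D. Ciubotaru, \emph{Generic unipotent standard modules}, arXiv:0909.5243.
\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle and R. Tange, \emph{Closed orbits and uniform $S$-instability in geometric invariant theory}, Trans. Amer. Math. Soc. 365 (2013).
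\bibitem{BDK} J. Bernstein, P. Deligne and D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. 47 (1986).
\bibitem{BB} A. Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973).
\bibitem{CS} W. Casselman and F. Shahidi, \emph{On irreducibility of standard modules for generic representations}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{Da} J.-F. Dat, \emph{$\nu$-tempered representations of $p$-adic groups, I: $l$-adic case}, Duke Math. J. 126 (2005).
\bibitem{DHKM} J.-F. Dat, D. Helm, R. Kurinczuk and G. Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. 37 (2024).
\bibitem{DLP} C. De Concini, G. Lusztig and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988).
\bibitem{Dr} J. Droschl, \emph{Lifting banal representations of classical groups}, arXiv:2604.07516.
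\bibitem{HS6} H. Halawi and A. Segal, \emph{The structure of degenerate principal series representations of exceptional groups of type $E_6$ over $p$-adic fields}, arXiv:1811.02974.
\bibitem{HS7} H. Halawi and A. Segal, \emph{The degenerate principal series representations of exceptional groups of type $E_7$ over $p$-adic fields}, arXiv:1911.12570.
\bibitem{HS8} H. Halawi and A. Segal, \emph{The degenerate principal series representations of exceptional groups of type $E_8$ over $p$-adic fields}, arXiv:2206.05667.
\bibitem{He} V. Heiermann, \emph{Op\'erateurs d'entrelacement et alg\`ebres de Hecke avec param\`etres d'un groupe r\'eductif $p$-adique: le cas des groupes classiques}, Selecta Math. 17 (2011).
\bibitem{HM} V. Heiermann and G. Mui\'c, \emph{On the standard modules conjecture}, Math. Z. 255 (2007).
\bibitem{Hu} J. Humphreys, \emph{Linear Algebraic Groups}, Springer, 1975.
\bibitem{K82} S.-I. Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo 28 (1982).
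\bibitem{K09} S. Kato, \emph{An exotic Deligne--Langlands correspondence for symplectic groups}, Duke Math. J. 148 (2009).
\bibitem{KL} D. Kazhdan and G. Lusztig, \emph{Proof of the Deligne--Langlands conjecture for Hecke algebras}, Invent. Math. 87 (1987).
\bibitem{KLM} Y. Kim, B. Liu and I. Mati\'c, \emph{Degenerate principal series in the general case}, arXiv:1905.13063.
\bibitem{Ku} R. Kurinczuk, \emph{$\ell$-modular representations of unramified $p$-adic $U(2,1)$}, Algebra Number Theory 8 (2014).
\bibitem{Lu} C. Luo, \emph{Muller type irreducibility criterion for generalized principal series}, arXiv:1903.07278.
\bibitem{MS} A. M\'inguez and V. S\'echerre, \emph{Repr\'esentations lisses modulo $\ell$ de $GL_m(D)$}, Duke Math. J. 163 (2014).
\bibitem{Mu} I. Muller, \emph{Int\'egrales d'entrelacement pour un groupe de Chevalley sur un corps $p$-adique}, Lecture Notes in Math. 739, Springer, 1979.
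\bibitem{So} M. Solleveld, \emph{Endomorphism algebras and Hecke algebras for reductive $p$-adic groups}, J. Algebra 606 (2022).
\bibitem{St} R. Steinberg, \emph{Torsion in reductive groups}, Adv. Math. 15 (1975).
\bibitem{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
\end{thebibliography}

\end{document}
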